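\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ov}{\overline}

\begin{document}

\title{A manifestly commutative polytope for Littlewood--Richardson coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Azenhas, King and Terada accounted for the symmetry $c_{\mu\nu}^\lambda=c_{\nu\mu}^\lambda$ of Littlewood--Richardson (LR) coefficients by a bijection $\sigma^{(n)}$ between two different sets of hives, and proved that it is an involution. We show that both sets are in piecewise linear bijection with the integer points of a single convex polytope, whose defining inequalities are unchanged when $\mu$ and $\nu$ are exchanged. Each set of hives has two such bijections with the polytope, and $\sigma^{(n)}$ converts either one into the other. The polytope depends on $\mu$ and $\nu$ only through $\mu+\nu$ and the numbers $\min(\mu_k-\mu_l,\nu_k-\nu_l)$, and it grows with the latter. This gives explicit injections throughout the range of the Lam--Postnikov--Pylyavskyy inequalities, recently proved by Speyer, and a counting rule for the differences. When $\mu=\nu$, the parity of one linear form separates the symmetric square from the exterior square. We also show that for $n\geq3$ no lattice point model given by a convex cone can make $\sigma^{(n)}$ itself linear.
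\end{abstract}

\section{Introduction and statement of results}\label{Sec-intro}

Fix an integer $n\geq2$. All partitions in this paper have at most $n$ parts, and $s_\lambda$ denotes a Schur function in $n$ variables. The Littlewood--Richardson (LR) coefficients are defined by
\[
 s_\mu\,s_\nu=\sum_\lambda c_{\mu\nu}^\lambda\,s_\lambda\,.
\]
The number $c_{\mu\nu}^\lambda$ is the cardinality of the set $\cH^{(n)}(\lambda,\mu,\nu)$ of LR hives, which are the integer points of a convex polytope in $\R^{(n-1)(n-2)/2}$ \cite{KT,Bu}. Exchanging $\mu$ and $\nu$ changes this polytope. The main theorem of Azenhas, King and Terada \cite{AKT}, see also \cite{TKA}, is that a certain path removal procedure defines a bijection
\[
 \sigma^{(n)}:\cH^{(n)}(\lambda,\mu,\nu)\longrightarrow\cH^{(n)}(\lambda,\nu,\mu)
\]
and that this bijection is an involution.

Our purpose is to strengthen this from an involution between two sets to an equality between two polytopes. We construct a polytope $\cP(\lambda,\mu,\nu)$, again in $\R^{(n-1)(n-2)/2}$ and again cut out by inequalities that are linear in the coordinates and the three partitions jointly, such that
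\begin{equation}\label{Eq-rule}
 c_{\mu\nu}^\lambda=\#\{\hbox{integer points of }\cP(\lambda,\mu,\nu)\}
 \qquad\hbox{and}\qquad
 \cP(\lambda,\mu,\nu)=\cP(\lambda,\nu,\mu)\,.
\end{equation}

\subsection{Commutativity bijections and symmetric rules}

Pak and Vallejo \cite{PV} conjectured that the known commutativity bijections all coincide. Danilov and Koshevoy \cite{DK} proved this for tableau switching and the commutors of Henriques and Kamnitzer \cite{HK}, and Azenhas \cite{Az} settled the remaining case of $\sigma^{(n)}$. Of the twelve symmetries of LR coefficients generated by permuting and dualising the three weights, hives exhibit six by linear maps. Commutativity is one of the other six; compare \cite{PV,ACM}. Thomas and Yong \cite{TY} have given an $S_3$-symmetric rule, but it counts growth diagrams and is not a rule by integer points of a polytope.

The work closest to ours is that of Speyer \cite{Sp}. By stopping the octahedron recurrence of \cite{HK} half way he obtained arrays called skeps. These count $c_{\mu\nu}^\lambda$, and a single, still non-linear, step of the recurrence exchanges $\mu$ and $\nu$. He observed that once half the labels of a skep are fixed, the others are subject only to bounds on their differences. Combining this with the Ahlswede--Daykin inequality, he proved the conjecture of Lam, Postnikov and Pylyavskyy \cite{LPP,DP}. With the notation
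\begin{equation}\label{Eq-m}
 m_{kl}(\mu,\nu)=\min(\mu_k-\mu_l,\ \nu_k-\nu_l)\qquad(1\leq k\leq l\leq n),
\end{equation}
it states that $c_{\mu\nu}^\lambda\leq c_{\mu'\nu'}^\lambda$ whenever
\begin{equation}\label{Eq-LPP}
 \mu+\nu=\mu'+\nu'\qquad\hbox{and}\qquad m_{kl}(\mu,\nu)\leq m_{kl}(\mu',\nu')\quad\hbox{for all }k<l\,.
\end{equation}
This proof, like its extensions in \cite{LN,Liu}, does not supply an injection. Combinatorial treatments of special cases are given in \cite{NP,NNW}. The order (\ref{Eq-LPP}) also arises in the study of fusion products \cite{CFS,DFA}. In that setting Barth and Kus \cite{BK} found polytopes for Lie algebras of rank two, and we claim no novelty for $n\leq3$. To our knowledge no rule of the form (\ref{Eq-rule}) was known for general $n$.

\subsection{Our commutative Littlewood--Richardson rule}

Sections~\ref{Sec-notation} and \ref{Sec-skeps} contain known material: an expression for $\sigma^{(n)}$ as a product of toggles, and Speyer's bijection from hives to skeps, of which we give a short proof.

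The polytope is defined in Section~\ref{Sec-polytope}, in terms of walks along the diagonals of upright rhombi. Our main result, Theorem~\ref{The-main}, provides two bijections $\Phi^+_{\mu\nu}$ and $\Phi^-_{\mu\nu}$ from $\cH^{(n)}(\lambda,\mu,\nu)$ to its integer points, with
\[
 \sigma^{(n)}=(\Phi^-_{\nu\mu})^{-1}\,\Phi^+_{\mu\nu}=(\Phi^+_{\nu\mu})^{-1}\,\Phi^-_{\mu\nu}\,.
\]
The proof occupies Section~\ref{Sec-compression}. It is a Fourier--Motzkin elimination in which each eliminated variable is replaced by its position within the interval available to it. This is in the spirit of Stanley's passage from order polytopes to chain polytopes \cite{St,ABS}, but here the system of inequalities has cycles.

In Section~\ref{Sec-injections} we show that (\ref{Eq-LPP}) implies $\cP(\lambda,\mu,\nu)\subseteq\cP(\lambda,\mu',\nu')$. Commutativity thereby becomes one case of a transitive system of injections, and $c_{\mu'\nu'}^\lambda-c_{\mu\nu}^\lambda$ counts a set of hives recognisable in polynomial time (Theorem~\ref{The-inj}). In Section~\ref{Sec-squares} we obtain lattice point rules for the plethysms $s_2[s_\mu]$ and $s_{11}[s_\mu]$ (Theorem~\ref{The-squares}). Section~\ref{Sec-linear} shows that the passage to two bijections cannot be avoided, and that for odd $n$ the polytope also exhibits duality. We do not obtain a polytope exhibiting all twelve symmetries; see Section~\ref{Sec-conclusion}.

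\section{Notation and definitions}\label{Sec-notation}

Throughout, $\lambda$, $\mu$ and $\nu$ are partitions with $|\lambda|=|\mu|+|\nu|$, and $\pi=\mu+\nu$. We write $|\lambda|_k=\lambda_1+\cdots+\lambda_k$, with $|\lambda|_0=0$.

\subsection{Hives}

Let $\Delta=\{(i,j)\in\Z^2\mid 0\leq i\leq j\leq n\}$. A {\it labelling} is a function $g:\Delta\to\R$, and we write $g_{ij}$ for $g(i,j)$. With the indexing of \cite{AKT}, a labelling $a$ is a {\it hive} if for $1\leq i<j\leq n$
\begin{align*}
 a_{i-1,j-1}+a_{i,j-1}&\geq a_{i-1,j-2}+a_{ij}&&\hbox{(right-leaning rhombi)},\\
 a_{i-1,j-1}+a_{ij}&\geq a_{i-1,j}+a_{i,j-1}&&\hbox{(upright rhombi)},\\
 a_{i,j-1}+a_{ij}&\geq a_{i-1,j-1}+a_{i+1,j}&&\hbox{(left-leaning rhombi)}.
\end{align*}
Let $\cH_\R(\lambda,\mu,\nu)$ be the polytope of hives with $a_{jj}=|\lambda|_j$, $a_{0j}=|\mu|_j$ and $a_{in}=|\mu|+|\nu|_i$. Its set of integer points is $\cH^{(n)}(\lambda,\mu,\nu)$.

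The {\it height} of the vertex $(i,j)$ is $j-i$, and a vertex is {\it even} or {\it odd} according to the parity of its height. The vertices of height $0$ form the {\it base}. The other two sides form the {\it rim} $r_0,r_1,\ldots,r_{2n}$, where $r_k=(0,k)$ and $r_{n+k}=(k,n)$ for $0\leq k\leq n$. We call $r_n$ the {\it apex}. The vertices with $0<i<j<n$ are {\it interior}. Two vertices are {\it neighbours} if they differ by one of the {\it unit vectors} $(\pm1,0)$, $(0,\pm1)$.

\subsection{Toggles and the commutativity involution}

\begin{Definition}
An interior vertex $u$ has two {\it flanking pairs}, $\{u\pm(1,0)\}$ and $\{u\pm(0,1)\}$. A rim vertex $r_k$ with $0<k<2n$ has one, $\{r_{k-1},r_{k+1}\}$. For a labelling $g$ and a vertex $u$ off the base, set
\[
 F_g(u)=\max\{\,g(p)+g(q)\mid\{p,q\}\hbox{ is a flanking pair of }u\,\},\qquad \ov g(u)=F_g(u)-g(u)\,.
\]
To {\it toggle} $g$ at $u$ is to replace $g(u)$ by $\ov g(u)$. For $1\leq k\leq n$ let $t_k$ toggle at all vertices of heights $k,k+2,k+4,\ldots$, and put
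\[
 \psi=t_2t_3\cdots t_n\,,\qquad \tau=\psi^{-1}t_1\psi\,.
\]
\end{Definition}

Since $F_g(u)$ involves only vertices whose parity differs from that of $u$, each $t_k$ is an involution, and so is $\tau$. The next statement is our only link with the path removal procedure. The rule (\ref{Eq-rule}) does not depend on it.

\begin{Proposition}[\cite{HK,Az}]\label{Prop-sigma}
On $\cH^{(n)}(\lambda,\mu,\nu)$ we have $\sigma^{(n)}=\tau$.
\end{Proposition}

\begin{proof}
By \cite[Theorem 2 and Corollary 1]{Az}, $\sigma^{(n)}$ is the hive commutor of \cite{HK}, so only conventions need to be compared. Regard hives modulo additive constants. The factors of $\tau=t_n\cdots t_2t_1t_2\cdots t_n$ are the time steps of the octahedron recurrence of \cite[\S3]{HK}, run through a quarter of an octahedron. In \cite[\S4.2]{HK} the two tensor factors are placed on the base and the left side, and the commutor is defined to be $\tau R$, where $R$ is the rotation taking the lower right corner to the apex. It is proved there that this map corresponds to the crystal commutor, and hence is an involution.

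From $(\tau R)^2=\tau^2=R^3=1$ we get $\tau R=R\tau R^{-1}$. This is $\tau$ carried out with the lower left corner, where the two factors meet, as apex. Since $\tau$ commutes with the reflection fixing the apex, it is $\tau$ itself when the factors are placed on the rim.
\end{proof}

\section{Bijective map from hives to skeps}\label{Sec-skeps}

A {\it parallelogram} is a subset $\{x,y,x+\epsilon,y-\epsilon\}$ of $\Delta$, where $x$ and $y$ are neighbours and $\epsilon$ is a unit vector not parallel to $y-x$. We call $x$ and $y$ its {\it middle vertices}. One of them is even and the other is odd.

\begin{Definition}
Let $0\leq d\leq n-1$. A labelling $g$ is a {\it $d$-skep} if
\begin{enumerate}
\item[(S1)] $g(x+\epsilon)+g(y-\epsilon)\leq g(x)+g(y)$ for every parallelogram all of whose vertices have height at least $d$;
\item[(S2)] $g_{1,n-1}\leq g_{0n}$, this being required only if $d\leq n-2$.
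\end{enumerate}
A $0$-skep is called a {\it skep}, as in \cite{Sp}. Let $\cS(\lambda,\mu,\nu)$ be the set of skeps with
\begin{equation}\label{Eq-boundary}
 g_{kk}=|\lambda|_k\,,\qquad g(r_{2k})=|\pi|_k\,,\qquad g(r_{2k-1})=|\pi|_{k-1}+\mu_k\,.
\end{equation}
\end{Definition}

Call $u$ and $v$ {\it opposite} if they are opposite corners of an upright rhombus in $\Delta$, and in that case let $e_g(u,v)$ be the sum of the labels at the other two corners. For such a pair with $u$ off the base, consider the inequality
\[
 I_g(u,v):\qquad \ov g(u)+g(v)\leq e_g(u,v)\,.
\]

\begin{Lemma}\label{Lem-group}
Let $u$ be off the base. If $u$ is not the apex, then each parallelogram with middle vertex $u$ contains exactly one vertex $v$ opposite to $u$, and $I_g(u,v)$ is equivalent to the inequalities (S1) for all parallelograms that have $u$ as a middle vertex and contain $v$. If $u$ is the apex, it is not a middle vertex, its only opposite is $v=(1,n-1)$, and $I_g(u,v)$ is the inequality in (S2).
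\end{Lemma}

\begin{proof}
Take a parallelogram $\{u,y,u+\epsilon,v\}$ with $v=y-\epsilon$. Then $u-\epsilon\in\Delta$, because it shares one coordinate with $u$ and the other with $v$, and $u$ is off the base. So $u$ and $v$ are opposite, the other two corners being $y$ and $u-\epsilon$, and $\{u\pm\epsilon\}$ is a flanking pair of $u$. The inequality in (S1) can be written
\[
 g(u+\epsilon)+g(u-\epsilon)-g(u)+g(v)\leq e_g(u,v)\,.
\]
Conversely, if $u$ is not the apex and $v$ is opposite to $u$, each flanking pair of $u$ contains exactly one corner of their rhombus, and so arises from a parallelogram in this way. At the apex we have $F_g(u)=e_g(u,v)$.
\end{proof}

\begin{Lemma}\label{Lem-step}
Let $0\leq d\leq n-2$ and $h=t_{d+2}\,g$. Then $g$ is a $d$-skep if and only if $h$ is a $(d+1)$-skep and satisfies the hive inequalities for all rhombi whose least height is $d$.
\end{Lemma}

\begin{proof}
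Let $A$ be the set of vertices toggled by $t_{d+2}$. Classify parallelograms by the middle vertex $u$ whose height is congruent to $d$ modulo $2$.

If $u$ has height $d$, the parallelogram lies at heights $\geq d$ precisely when both neighbours of $u$ in it have height $d+1$. These parallelograms are the left- and right-leaning rhombi of least height $d$, and $g=h$ on them.

If $u\in A$, the parallelogram lies at heights $\geq d$, and it lies at heights $\geq d+1$ precisely when its vertex $v$ opposite to $u$ is also in $A$.

Suppose first that the apex is in $A$. Then (S2) is required of $h$ precisely when $(1,n-1)\in A$. By Lemma~\ref{Lem-group}:
\begin{itemize}
\item $g$ is a $d$-skep if and only if it satisfies the inequalities for the leaning rhombi of least height $d$, and $I_g(u,v)$ for all opposite $u,v$ with $u\in A$;
\item $h$ is a $(d+1)$-skep if and only if it satisfies $I_h(u,v)$ for all opposite $u,v\in A$.
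\end{itemize}
If the apex is not in $A$, then $d\leq n-3$, and the same two statements hold with (S2) added to each. In this case $g$ and $h$ agree at both vertices in (S2).

Now for $u,v\in A$ the inequality $I_g(u,v)$ reads $h(u)+g(v)\leq e_g(u,v)$, which is $I_h(v,u)$. For $u\in A$ and $v\notin A$, the vertex $v$ has height $d$, and $I_g(u,v)$ reads $h(u)+h(v)\leq e_h(u,v)$. These are the inequalities for the upright rhombi of least height $d$.
\end{proof}

\begin{Proposition}[Speyer \cite{Sp}]\label{Prop-skep}
The map $\psi$ is a piecewise linear homeomorphism from $\cH_\R(\lambda,\mu,\nu)$ to $\cS(\lambda,\mu,\nu)$, and is bijective on integer points.
\end{Proposition}

\begin{proof}
Every labelling is an $(n-1)$-skep, and $t_{d+3},\ldots,t_n$ change no label of height $\leq d+2$. Applying Lemma~\ref{Lem-step} for $d=n-2,\ldots,0$ therefore shows that $a$ is a hive if and only if $\psi a$ is a skep.

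The base is never toggled. The successive differences of $a$ along the rim are $\mu_1,\ldots,\mu_n,\nu_1,\ldots,\nu_n$, and a toggle at $r_k$ exchanges the $k$th and $(k+1)$th of them. By downward induction on $k$, the differences for $t_k\cdots t_n\,a$ are
\[
 \mu_1,\ldots,\mu_{k-1},\ \ \nu_1,\mu_k,\nu_2,\mu_{k+1},\ldots,\nu_{n-k+1},\mu_n,\ \ \nu_{n-k+2},\ldots,\nu_n\,.
\]
For $k=2$ this is (\ref{Eq-boundary}). Each $t_k$ is continuous, piecewise linear and preserves integrality.
\end{proof}

\begin{Example}\label{Ex-hive}
The running example of \cite{AKT} has $n=4$, $\lambda=(8,6,5,4)$, $\mu=(6,5,2,0)$ and $\nu=(5,4,1,0)$. With rows arranged by height, its hive $H$ is transformed as follows:
\[
\begin{array}{ccc}
H=\begin{array}{c}13\\13\quad18\\11\quad17\quad22\\6\quad14\quad19\quad23\\0\quad8\quad14\quad19\quad23\end{array}
&\overset{\psi}{\longmapsto}&
\begin{array}{c}20\\16\quad22\\11\quad19\quad23\\6\quad14\quad19\quad23\\0\quad8\quad14\quad19\quad23\end{array}\\[7ex]
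&&\downarrow t_1\\[1ex]
K=\begin{array}{c}10\\10\quad16\\9\quad15\quad21\\5\quad13\quad19\quad23\\0\quad8\quad14\quad19\quad23\end{array}
&\overset{\psi}{\longmapsto}&
\begin{array}{c}20\\15\quad21\\11\quad19\quad23\\5\quad13\quad19\quad23\\0\quad8\quad14\quad19\quad23\end{array}
\end{array}
\]
Here $K=\tau H$ is the partner hive found in \cite{AKT} by path removals.
\end{Example}

\section{A polytope symmetric in $\mu$ and $\nu$}\label{Sec-polytope}

Let $\Gamma$ be the graph on the odd vertices of $\Delta$ in which opposite vertices are joined. It has one edge for each upright rhombus. Its vertices on the rim are the {\it terminals} $b_k=r_{2k-1}$, for $1\leq k\leq n$. For $n=5$ it is drawn in bold below.
\[
\begin{tikzpicture}[x={(0.5cm,-0.65cm)},y={(0.5cm,0.65cm)}]
\foreach \i in {0,...,5}{\draw[gray](\i,\i)--(\i,5) (0,\i)--(\i,\i);}
\draw[gray](0,0)--(5,5);
\draw[ultra thick](0,1)--(4,5) (0,3)--(2,5) (1,2)--(0,3) (2,3)--(0,5) (3,4)--(2,5);
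\foreach \i/\j in {1/2,2/3,3/4,1/4}{\fill(\i,\j) circle (3.5pt);}
\foreach \i/\j in {0/1,0/3,0/5,2/5,4/5}{\draw[thick,fill=white](\i,\j) circle (3.5pt);}
\node[left=4pt] at (0,1){$b_1$};\node[left=4pt] at (0,3){$b_2$};\node[above=4pt] at (0,5){$b_3$};
\node[right=4pt] at (2,5){$b_4$};\node[right=4pt] at (4,5){$b_5$};
\end{tikzpicture}
\]
Number the interior odd vertices $v_1,\ldots,v_N$ in any order, fixed once and for all. Give $v_k$ the {\it rank} $k$, and give every terminal the rank $N+1$.

\begin{Definition}\label{Def-walk}
Let $W=(w_0,\ldots,w_s)$ be a walk in $\Gamma$ with $s\geq1$. Its {\it ends} are $w_0$ and $w_s$, its {\it inner vertices} are $w_1,\ldots,w_{s-1}$, and it is {\it closed} if $w_0=w_s$. It is {\it admissible} if
\begin{enumerate}
\item[(i)] every inner vertex has smaller rank than both ends, and
\item[(ii)] between any two occurrences of the same inner vertex there is a vertex of greater rank.
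\end{enumerate}
Its {\it value} in a labelling $g$ is
\[
 e_g(W)=\sum_{p=1}^{s}e_g(w_{p-1},w_p)-\sum_{p=1}^{s-1}g(w_p)\,.
\]
\end{Definition}

The inner vertex of greatest rank in an admissible walk occurs only once. Cutting the walk there shows by induction that $s\leq2^N$, so there are finitely many admissible walks. Reversal preserves both admissibility and value. Note also that $e_g(W)$ involves no label of a terminal.

\begin{Definition}\label{Def-P}
Let $\cP(\lambda,\mu,\nu)$ be the set of real labellings $z$ of the vertices of $\Delta$ other than the terminals, such that $z_{kk}=|\lambda|_k$ and $z(r_{2k})=|\pi|_k$ for $0\leq k\leq n$, and
\begin{enumerate}
\item[(P0)] $z_{1,n-1}\leq z_{0n}$ if $n$ is even;
\item[(P1)] $F_z(v)\leq z(v)$ for every interior odd vertex $v$;
\item[(P2)] $F_z(v)\leq e_z(W)$ for every such $v$ and every admissible walk $W$ from $v$ to $v$;
\item[(P3)] $|\pi|_k+|\pi|_{l-1}-e_z(W)\leq m_{kl}(\mu,\nu)$ for all $k\leq l$ and every admissible walk $W$ from $b_k$ to $b_l$.
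\end{enumerate}
\end{Definition}

The free coordinates are the $(n-1)(n-2)/2$ interior labels. Maxima occur only on the smaller side of an inequality, and minima only on the larger side. Thus (P0)--(P3) amount to finitely many homogeneous linear inequalities in $(z,\lambda,\mu,\nu)$ with integer coefficients. The partitions $\mu$ and $\nu$ enter only through $\pi$ and the $m_{kl}$, so that
\[
 \cP(\lambda,\mu,\nu)=\cP(\lambda,\nu,\mu)\,.
\]

\begin{Example}\label{Ex-three}
For $n=3$ the only coordinate is $z_{12}$. Put $B=|\pi|_1+|\pi|_2-z_{12}$, and define $A$ and $C$ by $\lambda=\pi-A(1,-1,0)-B(1,0,-1)-C(0,1,-1)$. The inequalities become
\begin{gather*}
 A,B,C\geq0,\qquad A\leq m_{12},\qquad C\leq m_{23},\qquad A+B+C\leq m_{13},\\
 2A+B\leq\pi_1-\pi_2,\qquad B+2C\leq\pi_2-\pi_3\,.
\end{gather*}
This should be compared with the type $A_2$ polytope of \cite{BK}.
\end{Example}

\begin{Example}\label{Ex-four}
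Take $\lambda$, $\mu$ and $\nu$ as in Example~\ref{Ex-hive}, with $v_1=(1,2)$ and $v_2=(2,3)$. In terms of $(p,x,y)=(z_{13},z_{12},z_{23})$ the polytope is given by
\begin{gather*}
 17\leq p\leq20,\\
 \max(25,\,p+8)\leq x\leq\min(27,\,p+9,\,2p-9),\\
 \max(37,\,p+19)\leq y\leq\min(38,\,p+20,\,2p+3),\\
 x+y\leq\min(p+46,\,2p+28,\,3p+11),\\
 2x+y\leq\min(2p+55,\,3p+37,\,4p+19).
\end{gather*}
For instance, $x+y\leq p+46$ comes from the walk $(b_1,v_1,v_2,b_4)$. The integer points are
\[
 (17,25,37),\quad(18,26,37),\quad(18,26,38),\quad(18,27,37),\quad(19,27,38),
\]
in agreement with $c^{8654}_{652,541}=5$.
\end{Example}

Our main result is the following.

\begin{Theorem}\label{The-main}
There are piecewise linear homeomorphisms
\[
 \Phi^+_{\mu\nu},\ \Phi^-_{\mu\nu}:\ \cH_\R(\lambda,\mu,\nu)\longrightarrow\cP(\lambda,\mu,\nu)=\cP(\lambda,\nu,\mu),
\]
each bijective on integer points, such that on $\cH^{(n)}(\lambda,\mu,\nu)$
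\begin{equation}\label{Eq-main}
 \Phi^-_{\nu\mu}\,\sigma^{(n)}=\Phi^+_{\mu\nu}\qquad\hbox{and}\qquad\Phi^+_{\nu\mu}\,\sigma^{(n)}=\Phi^-_{\mu\nu}\,.
\end{equation}
In particular $\cP(\lambda,\mu,\nu)$ is bounded and has exactly $c_{\mu\nu}^\lambda$ integer points.
\end{Theorem}

The statement contains the involution theorem of \cite{AKT}, since (\ref{Eq-main}) gives $\Phi^+_{\mu\nu}\,\sigma^{(n)}\sigma^{(n)}=\Phi^-_{\nu\mu}\,\sigma^{(n)}=\Phi^+_{\mu\nu}$.

\section{Compression of skeps and proof of the main theorem}\label{Sec-compression}

We pass from skeps to the polytope by changing one label at a time.

\begin{Definition}\label{Def-C}
For $0\leq k\leq N$ let $\cC_k(\lambda,\mu,\nu)$ be the set of labellings $g$ that satisfy (\ref{Eq-boundary}), (P0) and
\begin{enumerate}
\item[(C1)] $F_g(v_j)\leq g(v_j)$ for $1\leq j\leq k$;
\item[(C2)] $\ov g(w_0)+g(w_s)\leq e_g(W)$ for every admissible walk $W=(w_0,\ldots,w_s)$ whose inner vertices have rank $\leq k$, and which either is closed or has both ends of rank $>k$.
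\end{enumerate}
Let $\iota_k$ be the operation of toggling at all odd vertices of rank $>k$, including the terminals.
\end{Definition}

For a closed walk the left-hand side of (C2) is $F_g(w_0)$, which involves only even vertices.

\begin{Lemma}\label{Lem-ends}
\begin{enumerate}
\item[(1)] $\cC_0(\lambda,\mu,\nu)=\cS(\lambda,\mu,\nu)$ and $\iota_0=t_1$.
\item[(2)] Erasing the terminal labels identifies $\cC_N(\lambda,\mu,\nu)$ with $\cP(\lambda,\mu,\nu)$.
\item[(3)] $\iota_k$ maps $\cC_k(\lambda,\mu,\nu)$ bijectively to $\cC_k(\lambda,\nu,\mu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For $k=0$ the walks in (C2) are the oriented edges of $\Gamma$, and (C2) consists of the inequalities $I_g(u,v)$ for opposite odd $u,v$. Every parallelogram has an odd middle vertex. By Lemma~\ref{Lem-group}, these inequalities are equivalent to (S1), together with (S2) if $n$ is odd. If $n$ is even, (S2) is (P0).

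(2) By (\ref{Eq-boundary}),
\begin{equation}\label{Eq-terminal}
 g(b_k)=|\pi|_{k-1}+\mu_k\,,\qquad \ov g(b_k)=|\pi|_{k-1}+\nu_k\,.
\end{equation}
Hence for $k\leq l$
\begin{align*}
 \ov g(b_k)+g(b_l)&=|\pi|_k+|\pi|_{l-1}-(\mu_k-\mu_l),\\
 \ov g(b_l)+g(b_k)&=|\pi|_k+|\pi|_{l-1}-(\nu_k-\nu_l).
\end{align*}
So the conditions (C2) for a walk from $b_k$ to $b_l$ and for its reverse are together equivalent to (P3). The closed walks at interior vertices give (P2), and (C1) is (P1).

(3) By (\ref{Eq-terminal}), $\iota_k$ exchanges $\mu$ and $\nu$ in the boundary conditions. It does not affect (P0), (C1) or the value of any walk in (C2). It turns the inequality (C2) for a walk into that for its reverse.
\end{proof}

Now let $1\leq k\leq N$, and let $\cW_k$ be the set of admissible walks from $v_k$ to a vertex of rank $>k$. This set is not empty: move up the vertical line of $\Gamma$ from $v_k$, and stop at the first vertex of rank $>k$. Writing $w$ for the last vertex of $W$, put
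\[
 X_k^+(g)=\min_{W\in\cW_k}\big(e_g(W)-\ov g(w)\big),\qquad
 X_k^-(g)=\min_{W\in\cW_k}\big(e_g(W)-g(w)\big).
\]
None of $X_k^+(g)$, $X_k^-(g)$ and $F_g(v_k)$ depends on $g(v_k)$. The next lemma is the heart of the construction.

\begin{Lemma}\label{Lem-interval}
The conditions defining $\cC_{k-1}(\lambda,\mu,\nu)$ and $\cC_k(\lambda,\mu,\nu)$ that do not involve $g(v_k)$ are the same. Those that do involve it are equivalent to
\begin{align}
 F_g(v_k)-X_k^-(g)&\leq g(v_k)\leq X_k^+(g)&&\hbox{for }\cC_{k-1}\,,\label{Eq-before}\\
 F_g(v_k)&\leq g(v_k)\leq X_k^+(g)+X_k^-(g)&&\hbox{for }\cC_k\,.\label{Eq-after}
\end{align}
\end{Lemma}

\begin{proof}
Both systems contain (\ref{Eq-boundary}), (P0) and (C1) for $j<k$. Both contain (C2) for those walks with inner ranks $<k$ that are closed or have both ends of rank $>k$. None of these conditions involves $g(v_k)$.

The remaining conditions for $\cC_{k-1}$ are (C2) for the walks in $\cW_k$ and for their reverses. These say that $\ov g(v_k)\leq X_k^-(g)$ and $g(v_k)\leq X_k^+(g)$ respectively, which is (\ref{Eq-before}).

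The remaining conditions for $\cC_k$ are $F_g(v_k)\leq g(v_k)$ and (C2) for the admissible walks $W$ whose inner vertex of greatest rank is $v_k$. Such a walk passes through $v_k$ once, and its ends have rank $>k$. It therefore consists of the reverse of some $W_1\in\cW_k$ followed by some $W_2\in\cW_k$. Conversely, every such concatenation is admissible, since $v_k$ separates the inner vertices of $W_1$ from those of $W_2$. We have
\[
 e_g(W)=e_g(W_1)+e_g(W_2)-g(v_k)\,.
\]
If $W_1$ and $W_2$ end at $w$ and $w'$, then (C2) for $W$ reads
\[
 g(v_k)\leq\big(e_g(W_1)-\ov g(w)\big)+\big(e_g(W_2)-g(w')\big).
\]
As $W_1$ and $W_2$ range independently over $\cW_k$, we obtain (\ref{Eq-after}).
\end{proof}

The intervals (\ref{Eq-before}) and (\ref{Eq-after}) are translates of one another. They may be matched either by a translation or by a reflection.

\begin{Definition}
The {\it compression operators} $\varphi_k^+$ and $\varphi_k^-$ change only the label at $v_k$, and do so by
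\[
 (\varphi_k^+g)(v_k)=g(v_k)+X_k^-(g)\,,\qquad(\varphi_k^-g)(v_k)=\ov g(v_k)+X_k^+(g)\,.
\]
\end{Definition}

\begin{Lemma}\label{Lem-compress}
Each $\varphi_k^\pm$ is a piecewise linear homeomorphism from $\cC_{k-1}(\lambda,\mu,\nu)$ to $\cC_k(\lambda,\mu,\nu)$, bijective on integer points, and
\begin{equation}\label{Eq-intertwine}
 \iota_k\,\varphi_k^\pm=\varphi_k^\mp\,\iota_{k-1}\,.
\end{equation}
\end{Lemma}

\begin{proof}
When all other labels are fixed, each operator maps the interval (\ref{Eq-before}) onto (\ref{Eq-after}). It has the form $g(v_k)\mapsto\pm g(v_k)+c$, where $c$ is a continuous piecewise linear function of the other labels and is an integer when they are. The first assertion now follows from Lemma~\ref{Lem-interval}.

The operation $\iota_{k-1}$ exchanges $g$ and $\ov g$ at $v_k$ and at all odd vertices of greater rank. It preserves the value of each walk in $\cW_k$, so it exchanges $X_k^+$ and $X_k^-$. Hence the two sides of (\ref{Eq-intertwine}) agree at $v_k$. At all other vertices both sides act as $\iota_k$.
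\end{proof}

\begin{proof}[Proof of Theorem~\ref{The-main}]
Let $\Phi^\pm_{\mu\nu}$ be $\varphi_N^\pm\cdots\varphi_1^\pm\,\psi$ followed by the erasure of the terminal labels. By Proposition~\ref{Prop-skep} and Lemmas~\ref{Lem-ends} and \ref{Lem-compress}, it is a piecewise linear homeomorphism from $\cH_\R(\lambda,\mu,\nu)$ to $\cP(\lambda,\mu,\nu)$, bijective on integer points. Since $\psi\tau=\iota_0\psi$, repeated use of (\ref{Eq-intertwine}) gives
\[
 \varphi_N^\mp\cdots\varphi_1^\mp\,\psi\,\tau=\iota_N\,\varphi_N^\pm\cdots\varphi_1^\pm\,\psi\,.
\]
The operation $\iota_N$ changes only terminal labels, so $\Phi^\mp_{\nu\mu}\,\tau=\Phi^\pm_{\mu\nu}$. Proposition~\ref{Prop-sigma} now yields (\ref{Eq-main}).
\end{proof}

\begin{Example}\label{Ex-adjoint}
Let $n=3$, $\lambda=(3,2,1)$ and $\mu=\nu=(2,1,0)$. The two hives have $a_{12}=4$ and $a_{12}=5$, and $\psi$ leaves this label unchanged. Here $F_g(v_1)=9$ and $X_1^\pm=5$. So $\Phi^+$ sends the two hives to $z_{12}=9$ and $10$, while $\Phi^-$ sends them to $10$ and $9$. Accordingly $\sigma^{(3)}$ exchanges them.
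\end{Example}

\section{Injective maps from $\cH^{(n)}(\lambda,\mu,\nu)$ to $\cH^{(n)}(\lambda,\mu',\nu')$}\label{Sec-injections}

For $H\in\cH^{(n)}(\lambda,\mu,\nu)$ and $k<l$, put $z=\Phi^+_{\mu\nu}H$ and
\[
 d_{kl}(H)=|\pi|_k+|\pi|_{l-1}-\min_W e_z(W)\,,
\]
where $W$ runs over the admissible walks from $b_k$ to $b_l$. Although these walks are numerous, they need never be listed.

\begin{Lemma}\label{Lem-time}
The maps $\Phi^\pm_{\mu\nu}$, their inverses and the numbers $d_{kl}$ can be computed with $O(n^6)$ additions, subtractions and comparisons. This takes polynomial time when the integer labels are written in binary.
\end{Lemma}

\begin{proof}
For vertices $w,w'$ of $\Gamma$ of rank $>k$, possibly equal, let $D_k(w,w')$ be the least value $e_z(W)$ of an admissible walk from $w$ to $w'$ with inner ranks $\leq k$, or $+\infty$ if there is none. The decomposition in the proof of Lemma~\ref{Lem-interval} gives a recursion of Floyd--Warshall type:
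\[
 D_k(w,w')=\min\big(D_{k-1}(w,w'),\ D_{k-1}(w,v_k)+D_{k-1}(v_k,w')-z(v_k)\big).
\]
The numbers $X_k^\pm$ are found from the $D_{k-1}(v_k,w)$ and the skep labels. To compute $\Phi^\pm$, apply $\psi$ and then find $z(v_k)$ and $D_k$ alternately for $k=1,\ldots,N$. The $d_{kl}$ are read off from $D_N$. To invert, find all the $D_k$ from $z$, recover the skep labels at $v_N,\ldots,v_1$ in that order, and apply $\psi^{-1}$.

There are $O(n^2)$ stages, each costing $O(n^4)$ operations. Each stage multiplies the largest finite absolute value in use by at most a constant, so all numbers have polynomially many digits.
\end{proof}

\begin{Theorem}\label{The-inj}
Suppose that $(\mu,\nu)$ and $(\mu',\nu')$ satisfy (\ref{Eq-LPP}).
\begin{enumerate}
\item[(1)] We have $\cP(\lambda,\mu,\nu)\subseteq\cP(\lambda,\mu',\nu')$.
\item[(2)] The map $J_{\mu\nu}^{\mu'\nu'}=(\Phi^+_{\mu'\nu'})^{-1}\Phi^+_{\mu\nu}$ is a piecewise linear injection from $\cH^{(n)}(\lambda,\mu,\nu)$ to $\cH^{(n)}(\lambda,\mu',\nu')$, computable in polynomial time. These maps satisfy $J_{\mu\nu}^{\mu\nu}={\rm id}$ and $J_{\mu'\nu'}^{\mu''\nu''}J_{\mu\nu}^{\mu'\nu'}=J_{\mu\nu}^{\mu''\nu''}$ whenever both factors are defined.
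\item[(3)] The difference $c_{\mu'\nu'}^\lambda-c_{\mu\nu}^\lambda$ is the number of $H\in\cH^{(n)}(\lambda,\mu',\nu')$ such that $d_{kl}(H)>m_{kl}(\mu,\nu)$ for some $k<l$. In particular it lies in the class $\#\mathrm P$, with the partitions given in binary.
\end{enumerate}
\end{Theorem}

\begin{proof}
The two polytopes are defined by the same conditions, apart from the right-hand sides of (P3) for $k<l$. This gives (1), and (2) follows from Theorem~\ref{The-main} and Lemma~\ref{Lem-time}. For the same reason, $\Phi^+_{\mu'\nu'}H$ lies in $\cP(\lambda,\mu,\nu)$ if and only if $d_{kl}(H)\leq m_{kl}(\mu,\nu)$ for all $k<l$. This gives the count in (3). The labels of $H$ lie between $0$ and $|\lambda|$, and the condition on $H$ can be tested in polynomial time by Lemma~\ref{Lem-time}.
\end{proof}

The special case $J_{\mu\nu}^{\nu\mu}$ is an involutive commutativity bijection. It is the identity when $\mu=\nu$, so by Example~\ref{Ex-adjoint} it differs from $\sigma^{(n)}$ and from all the bijections known to coincide with $\sigma^{(n)}$.

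\begin{Example}
In Example~\ref{Ex-four}, replace the two factors by $(7,5,2,0)$ and $(4,4,1,0)$. This lowers $m_{12}$, $m_{13}$ and $m_{14}$ by one. It imposes the further conditions $x\leq p+8$, $x+y\leq p+45$ and $2x+y\leq3p+36$. Only $(17,25,37)$ and $(18,26,37)$ remain, so $c^{8654}_{752,441}=2$.
\end{Example}

\section{Fixed points of the involution and the splitting of tensor squares}\label{Sec-squares}

Let $V_\mu$ be the irreducible $GL_n(\mathbb C)$-module with character $s_\mu$. Carr\'e and Leclerc \cite{CL} decomposed $S^2V_\mu$ and $\bigwedge^2V_\mu$ by means of domino tableaux. For plethysms in general there is no rule by integer points of polytopes \cite{KM}. In this case our polytope provides one.

For an integer point $z$ of $\cP(\lambda,\mu,\mu)$ put
\[
 q(z)=|\lambda|_1+\cdots+|\lambda|_{n-1}+z(v_1)+\cdots+z(v_N)\,,
\]
and let $f_\mu^\lambda$ be the number of hives in $\cH^{(n)}(\lambda,\mu,\mu)$ fixed by $\sigma^{(n)}$.

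\begin{Lemma}\label{Lem-fixed}
We have $f_\mu^\lambda=\sum_z(-1)^{z(v_1)+\cdots+z(v_N)}$, summed over the integer points of $\cP(\lambda,\mu,\mu)$.
\end{Lemma}

\begin{proof}
Let $T_k$ be the sum of $(-1)^{g(v_1)+\cdots+g(v_k)}$ over the integer points $g$ of $\cC_k(\lambda,\mu,\mu)$ fixed by $\iota_k$. Then $T_0=f_\mu^\lambda$. By (\ref{Eq-terminal}), $\iota_N$ fixes every point of $\cC_N(\lambda,\mu,\mu)$, so $T_N$ is the sum in the statement. It suffices to show that $T_{k-1}=T_k$.

Fix integer labels away from $v_k$ that satisfy the common conditions of Lemma~\ref{Lem-interval} and have $g=\ov g$ at all odd vertices of rank $>k$. Then $X_k^+=X_k^-=X$, say. Write $F=F_g(v_k)$, and disregard the sign coming from $v_1,\ldots,v_{k-1}$. A contribution to $T_{k-1}$ requires $g(v_k)=F/2$. By (\ref{Eq-before}) it is $1$ if $F$ is even and $F\leq2X$, and $0$ otherwise. By (\ref{Eq-after}) the contribution to $T_k$ is $\sum_{F\leq j\leq2X}(-1)^j$, which is the same.
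\end{proof}

The next lemma is a standard consequence of the theory of canonical bases.

\begin{Lemma}\label{Lem-trace}
The multiplicity of $V_\lambda$ in $S^2V_\mu$ minus its multiplicity in $\bigwedge^2V_\mu$ is $(-1)^{|\lambda|_1+\cdots+|\lambda|_{n-1}}f_\mu^\lambda$.
\end{Lemma}

\begin{proof}
Let $U=U(\mathfrak n^-)$, with Chevalley generators $f_1,\ldots,f_{n-1}$, and let $*$ be the anti-automorphism fixing each $f_i$. Put
\[
 M=\sum_i\big(f_i^{\mu_i-\mu_{i+1}+1}U+Uf_i^{\mu_i-\mu_{i+1}+1}\big).
\]
We use two known facts. First, $*$ permutes the canonical basis of $U$, and each $f_i^kU$ and $Uf_i^k$ is spanned by part of that basis \cite[Chapter 14]{Lu}. So the set $B$ of canonical basis elements of weight $\lambda-2\mu$ outside $M$ is a basis of the corresponding weight space of $U/M$. Secondly, the highest weight elements of weight $\lambda$ in the crystal $B_\mu\otimes B_\mu$ are the $b_\mu\otimes b$ with $b\in B$, and the crystal commutor sends $b_\mu\otimes b$ to $b_\mu\otimes b^*$ \cite{KaT}. The crystal commutor corresponds to the hive commutor \cite{HK}, so $*$ has $f_\mu^\lambda$ fixed points in $B$.

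The required difference is the trace of the flip of the two factors on the weight $\lambda$ part of $(V_\mu\otimes V_\mu)/\mathfrak n^-(V_\mu\otimes V_\mu)$. Let $v$ be a highest weight vector. Since $V_\mu=U/\sum_iUf_i^{\mu_i-\mu_{i+1}+1}$, the map $x\mapsto v\otimes xv$ identifies $U/M$ with this quotient. If $x$ is a product of $h$ generators, then $xv\otimes v\equiv(-1)^h\,v\otimes x^*v$ in the quotient. The trace is therefore $(-1)^hf_\mu^\lambda$ with $h=\sum_{k<n}(2|\mu|_k-|\lambda|_k)$.
\end{proof}

\begin{Theorem}\label{The-squares}
The multiplicity of $V_\lambda$ in $S^2V_\mu$ is the number of integer points $z$ of $\cP(\lambda,\mu,\mu)$ with $q(z)$ even. Its multiplicity in $\bigwedge^2V_\mu$ is the number with $q(z)$ odd.
\end{Theorem}

\begin{proof}
The two counts have the correct sum by Theorem~\ref{The-main}, and the correct difference by Lemmas~\ref{Lem-fixed} and \ref{Lem-trace}.
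\end{proof}

In Example~\ref{Ex-adjoint} the values of $q$ are $17$ and $18$, so $V_{321}$ occurs once in each of $S^2V_{21}$ and $\bigwedge^2V_{21}$.

\section{Observations on linear symmetries}\label{Sec-linear}

One might hope to improve Theorem~\ref{The-main} by finding a single bijection under which $\sigma^{(n)}$ itself becomes linear. This is impossible. Let $\cH^{(n)}$ denote the set of all LR $n$-hives.

\begin{Proposition}\label{Prop-nogo}
Let $n\geq3$. Let $\Psi$ be a bijection from $\cH^{(n)}$ to the set of integer points of a convex cone, such that the boundary $(\lambda,\mu,\nu)$ of $H$ is a linear function of $\Psi H$. Then $\Psi\sigma^{(n)}\Psi^{-1}$ is not the restriction of a linear map.
\end{Proposition}

\begin{proof}
There is a unique hive $H_1$ with boundary $((1,1),(1),(1))$, and a unique hive $H_2$ with boundary $((2,1,1),(1,1),(1,1))$. Both are fixed by $\sigma^{(n)}$. If the map were linear, it would fix $\Psi H_1+\Psi H_2$. This point corresponds to a hive with boundary $((3,2,1),(2,1),(2,1))$. But $\sigma^{(3)}$ fixes neither such hive, by Example~\ref{Ex-adjoint}, and the procedure of \cite{AKT} is unaffected by appending zero parts.
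\end{proof}

In the positive direction, for odd $n$ our polytope exhibits all four symmetries generated by commutativity and duality. Choose integers $p,q\geq|\lambda|$, and put $\mu^*_k=p-\mu_{n+1-k}$, $\nu^*_k=q-\nu_{n+1-k}$ and $\lambda^*_k=p+q-\lambda_{n+1-k}$.

\begin{Proposition}\label{Prop-dual}
Let $n$ be odd. Number the interior odd vertices by taking first those with $i+j<n$, then their mirror images $(n-j,n-i)$ in the same order, and last those on the axis $i+j=n$. Put $A(i,j)=\frac12(p+q)(i+j)-|\lambda|$ and
\[
 z^*_{ij}=\begin{cases}z_{n-j,n-i}+A(i,j)&\hbox{if $(i,j)$ is even},\\ z_{n-j,n-i}+2A(i,j)&\hbox{if $(i,j)$ is odd}.\end{cases}
\]
Then $z\mapsto z^*$ maps $\cP(\lambda,\mu,\nu)$ onto $\cP(\lambda^*,\mu^*,\nu^*)$, bijectively on integer points.
\end{Proposition}

\begin{proof}
Along an edge of $\Gamma$ the odd number $i+j$ changes by $0$ or $\pm2$. A walk passing from one side of the axis to the other therefore meets a vertex on the axis, and this outranks all interior vertices off the axis. So for a walk that is closed or joins two terminals, admissibility does not depend on which side is numbered first. Hence the mirror permutes the walks in (P2) and (P3).

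Adding $A$ at even vertices and $2A$ at interior odd ones increases $F_z(v)$ by $2A(v)$ and $e_z(W)$ by $A(w_0)+A(w_s)$. This preserves (P1) and (P2). For (P3), let $k'=n+1-l$, $l'=n+1-k$ and $\pi^*=\mu^*+\nu^*$. Then $m_{kl}(\mu^*,\nu^*)=m_{k'l'}(\mu,\nu)$ and
\[
 |\pi^*|_k+|\pi^*|_{l-1}=|\pi|_{k'}+|\pi|_{l'-1}+A(b_k)+A(b_l)\,,
\]
as required. The boundary labels correspond because $|\lambda^*|_k=|\lambda|_{n-k}+(p+q)k-|\lambda|$, and likewise for $\pi$. Finally, all the added quantities are integers.
\end{proof}

\section{Concluding remarks}\label{Sec-conclusion}

We have replaced the two hive polytopes related by the involution of \cite{AKT} with one polytope, in which commutativity is an equality of sets and the inequalities of Lam, Postnikov, Pylyavskyy and Speyer are inclusions.

Two natural statements remain unproved. The first is that for every $n$ there is a rule by integer points of polytopes in which all twelve symmetries are linear. Hives exhibit the rotations but not commutativity. Our polytope exhibits commutativity, and duality when $n$ is odd, but its construction singles out $\lambda$. We have neither combined the two nor shown that this is impossible. By Proposition~\ref{Prop-nogo}, the commutativity map of such a rule could not be $\sigma^{(n)}$ when $n\geq3$.

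The second concerns the grading on the fusion product of $V_\mu$ and $V_\nu$. Example~\ref{Ex-three} and Theorem~\ref{The-squares} lead us to ask whether the graded multiplicity of $V_\lambda$ is obtained by giving each integer point $z$ of $\cP(\lambda,\mu,\nu)$ the degree
\[
 \sum_{k=1}^{n-1}\big(|\pi|_k-|\lambda|_k\big)+\sum_{(i,j)\ \rm interior\ odd}\big(z_{ij}-z_{i-1,j}-z_{i,j+1}\big).
\]
An affirmative answer would extend the type $A_2$ result of \cite{BK} to all $n$.

\end{document}
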